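\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathpazo,amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\title{Greedy Survives Many Passes:\\ Lower Bounds for Hypergraph Matchings and Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider maximum matching in an $n$-vertex hypergraph whose edges, each of
size $p$, arrive in a stream that may be read many times. The greedy algorithm
gives a $p$-approximation in one pass. We prove that polylogarithmically many
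semi-streaming passes can improve this ratio by at most an absolute constant
factor. Precisely, there is a constant $c>0$ such that, for every fixed $p\ge3$,
a randomized algorithm that estimates the maximum matching size within a factor
$1+cp$, using $\tau$ passes and $S$ bits, must have
$\tau S\ge n^{1+\Omega(1/\log\log n)}$. The bound is unconditional and allows
unlimited computation. In particular, the multi-pass approximation schemes for
graph matching have no analogue for three-dimensional matching.

It follows that the best multi-pass ratio is $\Theta(p)$ for cardinality,
linear and monotone submodular objectives, under either a hypergraph matching
constraint or $p$ matroid constraints. The multi-pass algorithms of Chakrabarti
and Kale are therefore optimal up to a constant factor.
\end{abstract}

\section{Introduction}

Matchings and matroid intersections are classical subjects of combinatorial
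optimization. They have also become standard test cases for algorithms that
read a large input sequentially with little memory. For matchings in graphs,
the value of rereading the input is now clear. In one pass, the factor $2$ of
the greedy algorithm cannot be improved~\cite{ajx}. With a constant number of
passes, every factor $1+\eps$ is attainable~\cite{mcgregor}.

This paper asks what rereading is worth when edges have more than two
endpoints. Chakrabarti and Kale~\cite{ck} gave multi-pass algorithms for
hypergraphs with edges of size $p$, and for intersections of $p$ partition
matroids. Their ratios are $p+\eps$ for linear objectives and $p+1+\eps$ for
monotone submodular ones. NP-hardness does not explain this dependence on $p$,
because a streaming algorithm may compute for as long as it likes on what it has
stored. As far as we know, nothing ruled out a $(1+\eps)$-approximation for
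hypergraph matching, in a constant number of passes, for every fixed $p$.

\medskip

A hypergraph is \emph{$p$-partite} if its vertices are divided into $p$ parts and
every edge has exactly one vertex in each part. A \emph{matching} is a set of
pairwise disjoint edges, and $\nu(H)$ is the largest size of a matching in $H$.
An \emph{$\alpha$-estimate} for $H$ is a number between $\nu(H)/\alpha$ and
$\nu(H)$. The size of an $\alpha$-approximate matching is such a number, so
lower bounds for estimation also apply to finding a matching. An algorithm is
\emph{semi-streaming}~\cite{fkmsz} if it uses $n(\log n)^{O(1)}$ bits on
$n$-vertex inputs. Throughout, $p$ is fixed and $n$ grows.

\subsection{Our Results}

Our main theorem says that the approximation ratio must grow linearly with $p$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every
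$p\ge3$ there is an $\eta>0$ such that, for all large $n$, every randomized
algorithm that computes a $(1+cp)$-estimate for $n$-vertex $p$-partite
hypergraphs, using $\tau$ passes and $S$ bits of memory, satisfies
\[
  \tau S\ \ge\ n^{1+\eta/\log\log n}.
\]
For all sufficiently large $p$, the factor $1+cp$ can be replaced by $p/60000$.
\end{theorem}

Thus a semi-streaming algorithm needs $n^{\Omega(1/\log\log n)}$ passes to reach
the ratio $1+cp$. The proof gives the same bound on the total communication of
$O(p^3)$ players who share the edges and may interact for any number of rounds.
The theorem has the following two consequences.

\begin{theorem}\label{thm:matroid}
Fix $p\ge3$. Consider the problem of finding a largest common independent set
of $p$ partition matroids of rank at most $r$, whose ground set $E$ arrives in a
stream. No algorithm with $(\log|E|)^{O(1)}$ passes and $r(\log|E|)^{O(1)}$ bits
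achieves the ratio $1+cp$. This holds even if the matroids are known in advance
on a universe containing $E$.
\end{theorem}

\begin{theorem}\label{thm:msm}
There is a constant $\delta>0$ such that the bound on $\tau S$ in
Theorem~\ref{thm:main} holds for $(1+\delta)$-approximate maximum submodular
matching in simple bipartite graphs. This is so even when each edge arrives with
a color and the objective is the number of distinct colors in the matching.
\end{theorem}

For $p$-hypergraphs and $p$ partition matroids, with $p\ge3$, semi-streaming
memory and polylogarithmically many passes, we obtain this comparison.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c|c|c}
Objective & Cardinality & Linear & Monotone submodular\\ \hline
Attainable & $p$ (greedy) & $p+\eps$ \cite{ck} & $p+1+\eps$ \cite{ck}\\
Not attainable (this paper) & $1+cp$ & $1+cp$ & $1+cp$
\end{tabular}
\end{center}

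Instances of bounded degree fit in memory, so they cannot prove such a result.
We instead overlay $t=n^{\Omega(1/\log\log n)}$ of them on one vertex set and ask
whether one of them has a large matching. This raises two difficulties.

The first is that the union has large degrees, and large degrees tend to create
large matchings even if no single instance has one. Our main idea prevents
this. Each instance is assigned a direction in a high-dimensional torus, and
each matching induces a labeling of the torus. One part of every edge checks
that the label is \emph{unchanged} by a small random perturbation. Another part
makes edges collide unless the label \emph{does change} along the direction of
the edge. We show that a smoothed labeling can change along only $O(1)$ of the
$t$ directions at a typical point. So, locally, a matching can profit from only
$O(1)$ of the instances.

The second difficulty is that an algorithm must not be able to screen the
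instances cheaply and spend a later pass on the promising one. We tie each
instance to a noisy system of linear equations, divided among many players.
Detecting one planted system among $t$ then costs $\Omega(nt)$ bits of
communication, regardless of the number of rounds.

\subsection{Context}

For graphs, the first semi-streaming approximation scheme is due to
McGregor~\cite{mcgregor}, and schemes for weighted matching
followed~\cite{ahnguha,gkms}. Huang and Kobayashi~\cite{hk} recently gave
constant-pass algorithms for two matroids. Multi-pass lower bounds for graph
matching must therefore concern exact solutions~\cite{go} or the dependence on
$\eps$. For example, $\Omega(\log(1/\eps))$ passes are necessary, as shown
conditionally by Assadi and Sundaresan~\cite{as} and unconditionally by Liu,
Naidu, Nguyen and Sundaresan~\cite{lnns}.

For general $p$, Huang, Thiery and Ward~\cite{htw} extended the ratio $p+1+\eps$
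of~\cite{ck} to $p$-matchoids, which include intersections of $p$ arbitrary
matroids. The closest earlier lower bound is that of Feldman, Norouzi-Fard,
Svensson and Zenklusen~\cite{fnsz}. They showed that a \emph{single-pass}
$\alpha$-approximation for $p$ partition matroids needs
$\Omega(\e^{p/(8\alpha)}/p^2)$ memory when $\alpha\le p/(32\ln p)$. They also
ruled out the ratio $p-\eps$ in one pass when the matroids are accessible only
through a common independence oracle. Nisan's communication bound for set
packing~\cite{nisan} does allow interaction. Like the first bound
of~\cite{fnsz}, it is a function of the set size, and it does not exceed the
semi-streaming budget when $p$ is fixed. For coverage objectives, McGregor and
Vu~\cite{mv} proved a multi-pass barrier at $\e/(\e-1)$, already under a
cardinality constraint.

\subsection{Other Related Work}

In polynomial time, hypergraph matching has a $((p+1)/3+\eps)$-approximation
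\cite{cygan}, and monotone submodular maximization over $p$ matroids has a
$(p/2+o(p))$-approximation~\cite{st}. Hazan, Safra and Schwartz~\cite{hss} proved
hardness $\Omega(p/\log p)$. Lee, Svensson and Thiery~\cite{lst} raised this to
$p/(12+\eps)$ for large $p$, assuming $\mathsf{NP}\not\subseteq\mathsf{BPP}$. Fei,
Minzer and Wang~\cite{fmw} proved multi-pass lower bounds for constraint
satisfaction, in the regime of memory at most linear in the number of variables.

Several of our ingredients are borrowed. The encoding of labels by lines is
from~\cite{lst}, and the union bound over labelings follows~\cite{lm,lst}.
Shifting a grid along nearly orthogonal directions is the idea behind the
Ruzsa--Szemer\'edi graphs of Fischer et al.~\cite{fischer}, which Goel, Kapralov
and Khanna~\cite{gkk} brought to streaming. The way that most of our edges crowd
into a small vertex set resembles the matching contractors of Assadi et
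al.~\cite{contractors}. Using noise to limit the number of influential
directions is familiar from dictatorship tests~\cite{hastad}.
Lemma~\ref{lem:product} is a form of the theorem of Haramaty, Lee and
Viola~\cite{hlv} that bounded independence plus noise fools products, which they
also applied to communication. We combine it with a standard averaging of
information over independent instances, as in~\cite{bjks}. We prove all the
lemmas that we use.

\subsection{Motivation and Significance of Our Results}

For graphs, additional passes remove the approximation loss almost entirely.
Theorem~\ref{thm:main} shows that this stops at $p=2$, and it determines the
order of the loss for all larger $p$. The obstacle is information: it is present
for unweighted inputs, with no oracles, and when only the optimal value is
wanted.

The result has limits. We have not optimized the constant $c$, which is very
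small, and we do not determine the best coefficient of $p$. The memory bound is
only slightly superlinear, as is the one-pass bound for graphs in~\cite{gkk}, so
it leaves open what memory $n^{1.1}$ can achieve. We also do not determine the
best multi-pass ratio for submodular matching in graphs.

\section{Preliminaries}

The stream lists each edge once, in the same order in every pass. An algorithm
has unlimited computation and free access to a random string. It must succeed
with probability at least $2/3$ on every input. Logarithms are to base $2$.

In a \emph{protocol}, $k$ players with private inputs write on a shared
blackboard. The bits written form the \emph{transcript}, which we pad to a fixed
length and which includes the answer. For a deterministic protocol, the inputs
that give a particular transcript form a product set. If the players hold
disjoint sets of edges, they can simulate a $\tau$-pass, $S$-bit algorithm by
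writing down its memory in turn. With a final one-bit answer, this costs at most
$k\tau S+1$ bits.

\subsection{Encoding Labels by Lines}

Let $q$ be a prime. To a variable $v$ with labels in $\FF_q^b$ we attach the
$bq^2$ vertices $\{v\}\times[b]\times\FF_q^2$. For a label $a\in\FF_q^b$ and an
\emph{offset} $o\in\FF_q$, put
\[
  \Lambda(v,a,o)=\{(v,i,\xi,a_i\xi+o):\ i\in[b],\ \xi\in\FF_q\}.
\]
This set has one vertex for each of the $bq$ pairs $(i,\xi)$.

\begin{lemma}[after \cite{lst}]\label{lem:lines}
The sets $\Lambda(v,a,o)$ and $\Lambda(v,a',o')$ are disjoint if and only if
$a=a'$ and $o\ne o'$.
\end{lemma}
\begin{proof}
If $a_i\ne a_i'$ for some $i$, then $a_i\xi+o=a_i'\xi+o'$ has a solution $\xi$.
If $a=a'$, each of these equations reduces to $o=o'$.
\end{proof}

\subsection{A Framework for Multi-Pass Lower Bounds}\label{sec:framework}

Let $G$ be a finite abelian group. A \emph{system} consists of $N$
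\emph{tests}, each of which names three distinct variables. For an assignment
$B$ of elements of $G$ to the variables, $\ell_e(B)$ is the sum of the three
values named by test $e$. Let $k$ be a fixed integer that divides $N$.

\begin{definition}
A system is \emph{$k$-sparse} if, for every nonempty set of at most $N/k$ tests,
some variable is named by exactly one test of the set.
\end{definition}

The \emph{planted distribution} $\pi$ on $G^N$ is sampled as follows. Choose $B$
uniformly and form the vector $(\ell_e(B))_e$. Independently for each $e$,
\emph{keep} coordinate $e$ with probability $1/2$, and otherwise replace it by a
uniform element of $G$.

\begin{definition}
In the \emph{hidden system game}, the system is public and its tests are split
into sets $E_1,\dots,E_k$ of size $N/k$. There are $t$ vectors
$r_1,\dots,r_t\in G^N$. Player $i$ receives $r_j(e)$ for all $j\in[t]$ and
$e\in E_i$. In the \emph{null case}, the vectors are independent and uniform. In
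the \emph{planted case}, one of them, with a uniformly random index, is instead
drawn from $\pi$.
\end{definition}

\begin{lemma}[Hiding]\label{lem:hiding}
Suppose that the system is $k$-sparse and $N$ is large enough in terms of $k$.
If a deterministic protocol writes at most $Nt/(80k^3)$ bits, then its
transcripts in the null and planted cases are within total variation distance
$1/10$.
\end{lemma}

We prove Lemma~\ref{lem:hiding} in \textbf{Section~\ref{sec:comm}}.
\textbf{Section~\ref{sec:torus}} supplies the geometry.
\textbf{Section~\ref{sec:hard}} turns the game into a matching problem and proves
Theorem~\ref{thm:main} for large $p$. \textbf{Section~\ref{sec:small}} handles
the remaining $p\ge3$, and \textbf{Section~\ref{sec:cons}} derives
Theorems~\ref{thm:matroid} and~\ref{thm:msm}. One routine estimate is left to
the appendix.

\section{A Communication Bound via Noisy Equations}\label{sec:comm}

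Fix a $k$-sparse system. We first show that products of bounded functions of
the players' coordinates have nearly the same mean under $\pi$ as under the
uniform distribution. In this section, norms and unmarked expectations of
functions refer to the uniform distribution.

\begin{lemma}[after \cite{hlv}]\label{lem:product}
Let $D=N/(2k^2)$. For any functions $f_i:G^{E_i}\to[0,T]$,
\[
  \Big|\,\EE_\pi\prod_{i=1}^k f_i-\prod_{i=1}^k\EE f_i\,\Big|
  \le k\,2^{-D}\,T^k .
\]
\end{lemma}
\begin{proof}
Let $Y=(\ell_e(B))_e$ for a uniform $B$. Any set of at most $N/k$ coordinates of
$Y$ is uniformly distributed. Indeed, one test of the set has a variable that
the others do not name. Its coordinate is uniform and independent of the others,
so we may remove it and use induction.

Let $g_i(y)$ be the mean of $f_i$ after each coordinate of $y$ is resampled with
probability $1/2$. Then $0\le g_i\le T$ and
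$\EE_\pi\prod_i f_i=\EE_Y\prod_i g_i$. In the Fourier expansion over $G^{E_i}$,
passing from $f_i$ to $g_i$ multiplies a character that depends on exactly $w$
coordinates by $2^{-w}$. Write $g_i=g_i^{\lo}+g_i^{\hi}$, where $g_i^{\lo}$
collects the characters with $w\le D$. Both parts are real, and
\[
  \EE g_i^{\lo}=\EE f_i,\qquad \|g_i^{\lo}\|_2\le T,\qquad
  \|g_i^{\hi}\|_2\le 2^{-D}T .
\]
Now use the telescoping identity
\[
  \prod_i g_i=\prod_i g_i^{\lo}
   +\sum_{i=1}^k\Big(\prod_{h<i}g_h^{\lo}\Big)\,g_i^{\hi}\,
     \Big(\prod_{h>i}g_h\Big).
\]
The functions $\prod_i g_i^{\lo}$ and $(\prod_{h<i}g_h^{\lo})^2$ are sums of terms
that each depend on at most $2kD=N/k$ coordinates. The function $(g_i^{\hi})^2$
depends on at most $N/k$ coordinates. So all of these have the same mean at $Y$
as at a uniform point, where the blocks $E_i$ are independent. The first term of
the identity therefore has mean $\prod_i\EE f_i$. By Cauchy--Schwarz, the mean of
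the $i$th summand has absolute value at most
$T^{i-1}\cdot2^{-D}T\cdot T^{k-i}$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:hiding}}]
Let $\Pi$ be the transcript and $C$ its length. Write $\Pr_0$ for the null case
and $\Pr_j$ for the planted case with index $j$. Let $r_{ij}$ be the restriction
of $r_j$ to $E_i$. For a transcript $\sigma$, let $f_{\sigma ij}$ be the density
of $r_{ij}$, relative to the uniform distribution, in the null case conditioned
on $\Pi=\sigma$. The players' inputs remain independent under this conditioning.
Also, $\Pr_0$ and $\Pr_j$ agree once $r_j$ is given. Bayes' rule thus yields
\begin{equation}\label{eq:bayes}
  {\Pr}_j[\sigma]={\Pr}_0[\sigma]\cdot\EE_\pi\prod_i f_{\sigma ij}.
\end{equation}

Choose $T$ with $\log T=D/(2k)=N/(4k^3)$, and let
$\alpha_{\sigma ij}=\EE[f_{\sigma ij}\mathbf 1\{f_{\sigma ij}>T\}]$. Apply
Lemma~\ref{lem:product} to the functions
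$f_{\sigma ij}\mathbf 1\{f_{\sigma ij}\le T\}$, whose means are
$1-\alpha_{\sigma ij}$. This gives
\[
  \EE_\pi\prod_i f_{\sigma ij}\ge1-\sum_i\alpha_{\sigma ij}-k2^{-D/2}.
\]
By \eqref{eq:bayes}, the transcripts under $\Pr_0$ and $\Pr_j$ are at distance at
most
\begin{equation}\label{eq:tv}
  \sum_i\sum_\sigma{\Pr}_0[\sigma]\,\alpha_{\sigma ij}+k2^{-D/2}.
\end{equation}

Since $x\log x\ge-1$ for $x\ge0$, we have
$\alpha_{\sigma ij}\log T\le\EE[f_{\sigma ij}\log f_{\sigma ij}]+1$. The average
over $\sigma$ of the expectation on the right is the mutual information
$I(r_{ij};\Pi)$ in the null case. The $kt$ blocks $r_{ij}$ are independent in
that case, so $\sum_{i,j}I(r_{ij};\Pi)\le C$. Averaging \eqref{eq:tv} over $j$
bounds the distance between the null and planted transcripts by
\[
  \frac{C/t+k}{\log T}+k2^{-D/2}
  \le\frac1{20}+\frac{4k^4}{N}+k2^{-N/(4k^2)}\le\frac1{10}.\qedhere
\]
\end{proof}

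\section{Smooth Labelings of a Torus}\label{sec:torus}

From now on, $q\ge2^{16}$ is a fixed prime, and
\[
  Q=q^3,\qquad L=24Q,\qquad \theta=q^{-2},\qquad
  \gamma=\theta/L,\qquad \eps=\gamma^2/4 .
\]
The growing parameter is a dimension $d$. Asymptotic notation may hide
dependence on $q$ and $p$. Our torus is $\Gamma=(\ZZ_{Ld})^d$.

Let $t=\lfloor\exp(\eps^2d/4)\rfloor$. Fix \emph{directions}
$u_1,\dots,u_t\in\{-1,1\}^d$ with $|\ang{u_i,u_j}|\le\eps d$ for $i\ne j$. They
exist because a random pair violates this condition with probability at most
$2\exp(-\eps^2d/2)$, by Hoeffding's inequality, and there are fewer than $t^2/2$
pairs.

Direction $j$ defines a labeling $\lambda_j:\Gamma\to\ZZ_Q$ by
\[
  \lambda_j(x)=\Big\lfloor\frac{\ang{u_j,x}\bmod Ld}{24d}\Big\rfloor .
\]
Since $\ang{u_j,u_j}=d$, every integer $h$ satisfies
\begin{equation}\label{eq:shift}
  \lambda_j(x+24h\,u_j)=\lambda_j(x)+h \pmod Q .
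\end{equation}

A \emph{noise vector} is a random $z\in\ZZ^d$ with probability mass function
$\mu(z)\propto\exp(-\|z\|^2/(2d))$. Its coordinates are independent and
symmetric. For $v\in\ZZ^d$, completing the square and shifting the sum by $v$
gives
\begin{equation}\label{eq:mgf}
  \EE\exp(\ang{v,z}/d)=\exp(\|v\|^2/(2d)).
\end{equation}
Our first lemma says that noise rarely changes $\lambda_j$.

\begin{lemma}\label{lem:stable}
For every $j$, a uniform $x\in\Gamma$ and an independent noise vector $z$, we have
$\Pr[\lambda_j(x+z)\ne\lambda_j(x)]<0.06$.
\end{lemma}
\begin{proof}
By symmetry and \eqref{eq:mgf},
\[
  1+\frac{\EE z_1^2}{2d^2}\le\EE\cosh(z_1/d)=\e^{1/(2d)}\le1+\frac1d .
\]
Hence $\EE z_1^2\le2d$, and so $\EE|\ang{u_j,z}|\le\sqrt2\,d$. The residue
$\ang{u_j,x}$ is uniform in $\ZZ_{Ld}$. Adding an integer $\Delta$ moves it out of
its block of length $24d$ with probability at most $|\Delta|/(24d)$. The
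probability in question is thus at most $\sqrt2/24<0.06$.
\end{proof}

The second lemma applies to \emph{every} labeling, including randomized ones.
Let $g_a:\Gamma\to[0,1]$, for $a\in\ZZ_Q$, be functions with $\sum_a g_a=1$. The
\emph{smoothed label distribution} at $x$ is $P_x(a)=\EE\,g_a(x+z)$. For
$0\le h<Q$, define
\[
  J(x,h)=\{j\in[t]:\ P_x(a)-P_{x+24hu_j}(a)>\theta\text{ for some }a\}.
\]
The average size of this set is bounded independently of $t$.

\begin{lemma}[Few directions matter]\label{lem:few}
For every $h$, we have $\sum_{x\in\Gamma}|J(x,h)|\le q^{14}|\Gamma|$.
\end{lemma}
\begin{proof}
We begin with a single step in direction $u_j$. Put
\[
  \phi_j(z)=\frac{\mu(z-u_j)}{\mu(z)}-1=\exp\big(\ang{u_j,z}/d-1/2\big)-1 .
\]
A change of variable gives $P_{x+u_j}(a)-P_x(a)=\EE[g_a(x+z)\phi_j(z)]$. By
\eqref{eq:mgf}, we have $\EE\phi_j=0$ and
$\EE[\phi_i\phi_j]=\exp(\ang{u_i,u_j}/d)-1$. The latter is at most $2$ if $i=j$,
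and at most $2\eps$ otherwise.

Fix $x$ and $a$, and let $K=\{j:P_x(a)-P_{x+u_j}(a)>\gamma\}$. Summing over $K$
and applying Cauchy--Schwarz,
\[
  \gamma^2|K|^2
  \le\EE[g_a(x+z)^2]\cdot\EE\Big[\Big(\sum_{j\in K}\phi_j\Big)^2\Big]
  \le P_x(a)\big(2|K|+2\eps|K|^2\big).
\]
As $2\eps P_x(a)\le\gamma^2/2$, it follows that $|K|\le4P_x(a)/\gamma^2$. Let
$K(x)$ be the union of these sets over all labels $a$. Then
$|K(x)|\le4/\gamma^2$.

If $j\in J(x,h)$, the probability of some label falls by more than $\theta$ over
fewer than $L$ steps in direction $u_j$. One of these steps loses more than
$\theta/L=\gamma$. So $j\in K(x+iu_j)$ for some $0\le i<L$. For fixed $i$ and
$j$, the map $x\mapsto x+iu_j$ permutes $\Gamma$. Therefore
\[
  \sum_x|J(x,h)|
  \le\sum_{i=0}^{L-1}\sum_j\sum_x\mathbf 1\{j\in K(x+iu_j)\}
  =L\sum_x|K(x)|\le\frac{4L}{\gamma^2}\,|\Gamma| .
\]
Finally, $4L/\gamma^2=4\cdot24^3q^{13}=55296\,q^{13}\le q^{14}$.
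\end{proof}

\section{A Hard Family of Hypergraphs}\label{sec:hard}

We now build a random public structure, which contains a system in the sense of
Section~\ref{sec:framework}. We then map each input of the hidden system game to
a hypergraph.

The tests are the pairs $e=(x,h)$ with $x\in\Gamma$ and $0\le h<Q$. Put
\[
  N=Q|\Gamma|,\qquad V=2N/q=2q^2|\Gamma|,\qquad G=\FF_q^{16},\qquad k=16q^3 .
\]
For $d\ge2$ the number $k$ divides $N$, and we split the tests evenly among $k$
players in any fixed way.

There are five disjoint classes $X_1,\dots,X_5$ of $V$ variables each. The
classes $X_1$ and $X_2$ are copies of $\Gamma\times[2q^2]$. We call the first
component of such a variable its \emph{location}. These variables take labels in
$\ZZ_Q$, which we identify with $\FF_q^3$ by a fixed bijection. The variables of
$X_3,X_4,X_5$ take labels in $G$.

Each test $e=(x,h)$ chooses one variable $v_i(e)\in X_i$ for each $i$, and all
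choices are independent.
\begin{itemize}
\item For $i=1,2$, the location of $v_i(e)$ is $x+z$ for a fresh noise vector
$z$, and its second component is uniform.
\item For $i=3,4,5$, the variable $v_i(e)$ is uniform in $X_i$. These three
variables define $\ell_e$.
\end{itemize}
At each variable, number the tests that chose it $0,1,2,\dots$ in a fixed order.
Let $o_i(e)\in\FF_q$ be the number of $e$ at $v_i(e)$, reduced modulo $q$. This
completes the public structure.

The hypergraph has one vertex for each test, the vertices attached to each
variable, and a separate \emph{terminal} vertex $[y,a]$ for each $y\in\Gamma$
and $a\in\ZZ_Q$. For a test $e$, a label $a\in\ZZ_Q$ and a triple
$b=(b_3,b_4,b_5)\in G^3$, define the \emph{stem}
\[
  \Sigma(e,a,b)=\{e\}\ \cup\bigcup_{i=1,2}\Lambda(v_i(e),a,o_i(e))
  \ \cup\bigcup_{i=3,4,5}\Lambda(v_i(e),b_i,o_i(e)).
\]
Given $r_1,\dots,r_t\in G^N$, the edges of the hypergraph $H$ are the sets
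\begin{equation}\label{eq:edge}
  \Sigma(e,a,b)\cup\{[x+24h\,u_j,\ a]\}
\end{equation}
for all $e=(x,h)$, $j\in[t]$, $a\in\ZZ_Q$ and $b\in G^3$ with
$b_3+b_4+b_5=r_j(e)$. A set that arises more than once is listed once. The player
who owns $e$ can construct all the edges containing $e$ without communication.

A stem has $1+(2\cdot3+3\cdot16)q=54q+1$ vertices, and $H$ is
$(54q+2)$-partite. The tests form one part and the terminals form another. The
remaining vertices $(v,i,\xi,\cdot)$ are grouped by the class of $v$ and the pair
$(i,\xi)$. In total there are $2N+54q^2V=O(N)$ vertices.

\subsection{Analysis}

We need three facts: the system is sparse, a planted input gives a large
matching, and a null input does not. Probabilities below include the choice of
the public structure.

\begin{lemma}\label{lem:sparse}
The system is $k$-sparse with probability $1-o(1)$.
\end{lemma}

This is the usual expansion estimate for random systems. The calculation is in
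Appendix~\ref{app:sparse}.

\begin{lemma}\label{lem:planted}
In the planted case, $\nu(H)\ge N/5$ with probability at least $3/4-o(1)$.
\end{lemma}
\begin{proof}
Fix the planted index $j$, and let $B$ be the assignment used to sample $r_j$.
Call a test $e=(x,h)$ \emph{good} if
\begin{itemize}
\item each of its five variables was chosen by at most $q$ tests, and
\item $\lambda_j$ takes the value $\lambda_j(x)$ at the locations of both
$v_1(e)$ and $v_2(e)$.
\end{itemize}

Each variable is chosen by $N/V=q/2$ tests in expectation. For $X_1$ and $X_2$
this follows from translation invariance on $\Gamma$. Given $v_i(e)$, the number
of other tests that choose it is a sum of independent indicators with mean at
most $q/2$. By Chebyshev's inequality, it reaches $q$ with probability at most
$2/q$. Together with Lemma~\ref{lem:stable}, this shows that the expected
fraction of tests that are not good is at most $10/q+0.12<1/8$. By Markov's
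inequality, at least $N/2$ tests are good with probability at least $3/4$.

Each coordinate of $r_j$ is kept with probability $1/2$, independently of the
public structure. So, with probability at least $3/4-o(1)$, at least $N/5$ tests
are both good and kept. For each such test $e=(x,h)$, take the edge
\eqref{eq:edge} with direction $j$, label $a=\lambda_j(x)$ and $b_i=B(v_i(e))$.
It belongs to $H$ because $r_j(e)=\ell_e(B)$.

These edges are pairwise disjoint. Their tests are distinct. Two of them that
share a variable give it the same label and different offsets, so
Lemma~\ref{lem:lines} applies. Finally, the terminal $[y,a]$ of such an edge
determines its test: by \eqref{eq:shift}, $h=\lambda_j(y)-a\bmod Q$, and then
$x=y-24h\,u_j$.
\end{proof}

The next lemma shows that overlaying the $t$ instances does not create a large
matching.

\begin{lemma}\label{lem:null}
In the null case, $\nu(H)<111N/q$ with probability at least $1-q^{-V}$.
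\end{lemma}
\begin{proof}
An \emph{assignment} $A$ gives a label to every variable of all five classes.
There are $q^{54V}$ assignments. Fix one of them, before the public structure and
the input are sampled.

Let $g_a(y)$ be the fraction of the variables of $X_2$ at location $y$ to which
$A$ gives the label $a$. Define $P_x$ and $J(x,h)$ from these functions, as in
Section~\ref{sec:torus}. They depend only on $A$. For a test $e=(x,h)$, the
random label $A(v_2(e))$ has distribution exactly $P_x$.

Call a terminal $[y,a]$ \emph{popular} if $P_y(a)\ge\theta$. There are at most
$|\Gamma|/\theta=N/q$ popular terminals. Call a test $e=(x,h)$ \emph{lucky} for
$A$ if at least one of the following holds:
\begin{enumerate}
\item[(i)] $A(v_1(e))=A(v_2(e))=a$ for a label $a$ with $P_x(a)<2\theta$;
\item[(ii)] $r_j(e)=\ell_e(A)$ for some $j\in J(x,h)$.
\end{enumerate}
Conditioning on $v_1(e)$ shows that (i) has probability at most $2\theta$. Since
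the values $r_j(e)$ are uniform and independent of the variables chosen, (ii) has
probability at most $|J(x,h)|/q^{16}$. By Lemma~\ref{lem:few}, the expected
number of lucky tests is at most
\[
  2\theta N+q^{14}N/q^{16}=3N/q^2 .
\]

Whether $e$ is lucky depends only on its own five variables and its own values
$r_j(e)$. These events are therefore independent for different tests. Among
independent events whose probabilities sum to at most $m$, at least $w$ occur
with probability at most $m^w/w!\le(\e m/w)^w$. We take $m=3N/q^2$ and
$w=55V=110N/q$, for which this bound is at most $q^{-55V}$. A union bound now
shows that, with probability at least $1-q^{-V}$, \emph{every} assignment has
fewer than $110N/q$ lucky tests. Assume that this holds.

Let $M$ be a matching in $H$. By Lemma~\ref{lem:lines}, all edges of $M$ that use
a variable give it the same label. Extend these labels arbitrarily to an
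assignment $A$. Consider an edge of $M$, written as in \eqref{eq:edge}, whose
terminal $[y,a]$ is not popular for $A$. We have
\[
  A(v_1(e))=A(v_2(e))=a,\qquad \ell_e(A)=r_j(e),\qquad y=x+24h\,u_j .
\]
If $P_x(a)<2\theta$, then (i) holds. Otherwise $P_x(a)-P_y(a)>\theta$, so
$j\in J(x,h)$ and (ii) holds. Hence every edge of $M$ contains a popular terminal
or a lucky test. The edges are disjoint, so $|M|<N/q+110N/q$.
\end{proof}

Combining these lemmas with Lemma~\ref{lem:hiding} gives a communication bound
for matchings.

\begin{lemma}\label{lem:gap}
Let $d$ be large. Suppose that a public-coin protocol, with probability at least
$2/3$, accepts whenever $\nu(H)\ge N/5$ and rejects whenever $\nu(H)<111N/q$.
Then it writes more than $Nt/(80k^3)$ bits.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:planted}, the protocol accepts in the planted case with
probability at least $1/2-o(1)$. By Lemma~\ref{lem:null}, it accepts in the null
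case with probability at most $1/3+o(1)$. The difference is at least $1/6-o(1)$.

Suppose that it writes at most $Nt/(80k^3)$ bits. The public structure and the
coins have the same distribution in both cases, and fixing them makes the
protocol deterministic. By Lemmas~\ref{lem:sparse} and~\ref{lem:hiding}, the
difference is then at most $1/10+o(1)$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main} for large $p$}]
Let $q_0=65537$, which is prime, and let $p_0=54q_0+2$. For $p\ge p_0$, let $q$
be the largest prime with $54q+2\le p$. By Bertrand's postulate,
$q>(p-2)/108$. The ratio between the two thresholds of Lemma~\ref{lem:gap} is
\[
  \frac{N/5}{111N/q}=\frac{q}{555}>\frac{p-2}{59940}\ge\frac{p}{60000}.
\]
To make $H$ exactly $p$-partite, give each vertex of its first part $p-(54q+2)$
twins, one in each new part, and add the twins to every edge containing that
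vertex. This preserves $\nu(H)$ and leaves $O(N)$ vertices.

Given $n$, choose the largest $d$ for which there are at most $n$ vertices, and
add isolated vertices to reach $n$. We have $N=Q(Ld)^d$, and increasing $d$ by
one multiplies $N$ by $O(d)$. Hence $d=\Theta(\log n/\log\log n)$ and
$N=\Omega(n/\log n)$. It follows that $t=n^{\Omega(1/\log\log n)}$.

The players simulate an algorithm for $(p/60000)$-estimates and accept if its
output is at least $111N/q$. Lemma~\ref{lem:gap} gives $k\tau S+1>Nt/(80k^3)$,
and so $\tau S=\Omega(Nt)=n^{1+\Omega(1/\log\log n)}$.
\end{proof}

\section{Extension to Small Hyperedges}\label{sec:small}

Replacing each edge of $H$ by a gadget of triples would create as many vertices
as there are edges, and the bound would no longer be superlinear. However, $H$
has only $O(N)$ stems, and one gadget per stem is enough.

Take $q=q_0$. There are $NQ|G|^3=q^{51}N$ stems, each with $\kappa=54q+1$
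vertices. For each stem $\Sigma=\{s_1,\dots,s_\kappa\}$, create new vertices
$a_1,b_1,\dots,a_{\kappa+1},b_{\kappa+1}$ and $z_1,\dots,z_\kappa$. Then create
the triples
\begin{align*}
  &\{a_i,b_i,s_i\}\ \text{ and }\ \{a_{i+1},b_i,z_i\}
     &&\text{for } 1\le i\le\kappa,\\
  &\{a_{\kappa+1},b_{\kappa+1},y\}
     &&\text{for each terminal $y$ such that $\Sigma\cup\{y\}$ is an edge of $H$.}
\end{align*}
Call the resulting hypergraph $H'$. It has $O(N)$ vertices. It is $3$-partite,
the parts being the $a$-vertices, the $b$-vertices and all the others. The owner
of a test can construct the triples for all stems containing that test.

\begin{lemma}\label{lem:three}
We have $\nu(H')=W+\nu(H)$, where $W=\kappa q^{51}N$.
\end{lemma}
\begin{proof}
Each triple of a stem uses two consecutive vertices of the path
$a_1b_1a_2b_2\cdots a_{\kappa+1}b_{\kappa+1}$. So a matching of $H'$ has at most
$\kappa+1$ triples of that stem. If it has $\kappa+1$, they use the pairs
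$a_ib_i$, and their third vertices form an edge of $H$. The edges obtained in this
way from different stems are disjoint. Hence $\nu(H')\le W+\nu(H)$.

Conversely, take a maximum matching of $H$. For each of its edges, use the
corresponding $\kappa+1$ triples. For every other stem, use the $\kappa$ triples
$\{a_{i+1},b_i,z_i\}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}, concluded}]
Define $\delta$ by
\[
  1+\delta=\frac{W+N/5}{W+111N/q_0}.
\]
Then $\delta$ is a positive absolute constant. By Lemma~\ref{lem:three},
comparing a $(1+\delta)$-estimate for $H'$ with $W+111N/q_0$ solves the problem
of Lemma~\ref{lem:gap}. We add twins and isolated vertices and simulate the
algorithm as before. This proves the bound on $\tau S$ for
$(1+\delta)$-estimates, for every $p\ge3$.

Put $c=\min\{\delta/p_0,\,1/120000\}$. Then $1+cp\le1+\delta$ for $p<p_0$, and
$1+cp\le p/60000$ for $p\ge p_0$.
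\end{proof}

\section{Consequences for Matroids and Submodular Matchings}\label{sec:cons}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:matroid}}]
Fix the $p$ parts of the vertex set, and let the universe consist of all
possible edges. In the $i$th partition matroid, a set is independent if its
edges have distinct vertices in part $i$. These matroids do not depend on the
input, and their common independent sets are the matchings. Their ranks are at
most $n$, and $|E|\le n^p$. An algorithm as in the statement would have
$\tau S\le n(\log n)^{O(1)}$, contrary to Theorem~\ref{thm:main}.
\end{proof}

Cardinality is both linear and monotone submodular, so the lower bound covers
those objectives too. With the algorithms of~\cite{ck,htw}, the best ratio is
$\Theta(p)$ in each case.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:msm}}]
Regard each triple of $H'$ as a graph edge joining its $a$-vertex to its vertex in
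the third part, colored by its $b$-vertex. These two endpoints determine the
triple, so the bipartite graph is simple. The number of distinct colors is a
monotone submodular function of a set of edges.

A matching of $H'$ gives a graph matching whose colors are all distinct.
Conversely, keeping one edge of each color in a graph matching gives a matching
of $H'$. The optimal value is therefore $\nu(H')$, and the bound of
Section~\ref{sec:small} applies.
\end{proof}

\appendix

\section{Details of the Sparsity Estimate}\label{app:sparse}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:sparse}}]
A single test cannot violate sparsity. Fix a set of $s$ tests, where
$2\le s\le N/k$. If no variable of $X_3\cup X_4\cup X_5$ is named by exactly one
of them, then they use at most $s/2$ variables in each of these three classes.
For one class, this has probability at most
\[
  \binom{V}{\lfloor s/2\rfloor}\Big(\frac{s}{2V}\Big)^s
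  \le\Big(\frac{2\e V}{s}\Big)^{s/2}\Big(\frac{s}{2V}\Big)^s
  =\Big(\frac{\e qs}{4N}\Big)^{s/2}.
\]
The three classes are independent. So the probability that some set of $s$ tests
violates sparsity is at most
\[
  \Big(\frac{\e N}{s}\Big)^s\Big(\frac{\e qs}{4N}\Big)^{3s/2}
  =\Big(\frac{\e^5q^3s}{64N}\Big)^{s/2}
  \le\Big(\frac{4q^3s}{N}\Big)^{s/2}.
\]
Since $s\le N/(16q^3)$, this is at most $2^{-s}$. For each fixed $s$ it tends to
zero as $N$ grows. By dominated convergence, the sum over $s$ is $o(1)$.
\end{proof}

\end{document}
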